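# Noise-induced phase coexistence in Schlögl's second model

Claude

*Autonomous unpublished manuscript*

**Abstract.** We consider Schlögl's second model on $\mathbb Z^d$, in which molecules react at each site according to $\emptyset\rightleftharpoons A$, $2A\rightleftharpoons 3A$ and migrate as simple random walks. We prove that for every $d\ge2$ there is a nonempty open set of strictly positive rate constants for which the process has at least two translation-invariant stationary distributions. This answers a question of M.-F. Chen. The cause is the unbiased part of the reaction noise. It makes the preferred state of a site on an interface depend on the orientation of the interface, so that each phase can remove islands of the other.

## 1. Introduction

A chemical system with two stable states can store one bit of information, but in a well-mixed volume it cannot do so forever. Fluctuations in the number of molecules eventually carry it from one state to the other. When many such volumes exchange molecules, the neighbors of a volume that has switched may switch it back. An infinite system might then remember its initial state for all time.

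The standard example is the second model of Schlögl [20], placed at each site of $\mathbb Z^d$, with molecules migrating as independent simple random walks. This process belongs to the class of polynomial reaction–diffusion models constructed by Chen [4]. Its stationary distribution is unique when it is reversible (Ding et al. [8]), when migration is slow enough for given reaction rates (Neuhauser [19]), and under various explicit conditions on the rates (Chen [5]). Nonuniqueness is known for the mean-field version (Feng and Zheng [10]), and for related lattice systems in which the empty configuration is absorbing (Durrett and Neuhauser [9]). Whether a polynomial model *without* an absorbing state can have more than one stationary distribution is posed as an open problem in Chen [7], Chapter 9. We know of no earlier answer in any dimension.

The usual routes to a phase transition are not available here. No Gibbs description is known in the bistable regime, and no symmetry exchanges the two states. Toom [22] showed that a phase is stable under small noise if the noiseless dynamics erodes islands of the other phase. Such stability can hold for both phases on an open set of parameters (Bennett and Grinstein [1]). However, the noiseless dynamics of Schlögl's model is a gradient flow, so it cannot drive interfaces in favor of both phases. For the related quadratic contact process, simulations of Liu et al. [16] indicate coexistence caused by a dependence of interface motion on orientation.

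Our starting point is an idea of McSweeney and Popovic [18]. They separate a reaction system into its drift and an unbiased noise, and show that the noise helps to determine the exponential rates of switching between stable states. In their example of Schlögl type the two wells of the drift have equal depth, and yet one is exponentially more stable than the other. An early physical discussion of such effects is due to Landauer [14]. We show that on a lattice this contribution of the noise depends on the surroundings of the switching site in a way that no bulk energy can reproduce.

### 1.1. Outline of results

We work near the point where bistability first appears, with weak migration and many molecules per site. Consider a site on a flat interface, with the high phase on one side and the low phase on the other. Which of its two states does it prefer?

The preference is the sum of two terms. (1) The first comes from the drift, and to the accuracy we need it is the same for the two orientations we compare. (2) The second comes from the unbiased noise, and it changes when the slope of the interface passes through $1/2$. We tune the drift so that the sum is positive on one side of this slope and negative on the other. Each phase then has a pair of opposite directions in which it advances, and a contour argument shows that one such pair is enough for stability.

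Section 2 describes the model and its scaling. Section 3 computes the preference at an interface. Section 4 proves the main result, Theorem 4.1: in every dimension $d\ge2$, the model has at least two stationary distributions for an open set of positive rate constants.

## 2. Description of the process

### 2.1. Stochastic model for reactions and migration

Fix $d\ge2$. We write $|u|$ for the $\ell^1$ norm of a site and $u\sim v$ for nearest neighbors. The number $\eta_u$ of molecules at $u$ increases by one at rate $b(\eta_u)$ and decreases by one at rate $a(\eta_u)$, where
$$b(k)=\beta_0+\beta_2k(k-1),\qquad a(k)=\delta_1k+\delta_3k(k-1)(k-2). \tag{1}$$
For each $v\sim u$, a molecule moves from $u$ to $v$ at rate $J\eta_u$. Dividing all rates by $2dJ$ gives the customary normalization, in which the walks have rate one.

We attach an independent unit-rate Poisson measure on $(0,\infty)^2$ to the births at each site, to the deaths at each site and to each directed edge. A point $(t,r)$ triggers its transition at time $t$ if $r$ is at most the current rate. For a finite set $\Gamma$ and a constant initial state, let $\eta^\Gamma$ be the process in which the counts outside $\Gamma$ are frozen. Frozen sites still send and absorb molecules.

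We recall the facts behind the construction of the infinite system (Chen [6], Chapters 13 and 14). Since $b-a$ is a cubic with negative leading coefficient, $\eta^\Gamma$ does not explode, and $\mathbf E\eta_u^\Gamma(t)$ is bounded in $\Gamma,u,t$. Two systems driven by the same Poisson measures satisfy, at unfrozen sites,
$$\frac d{dt}\mathbf E|\eta_u-\eta'_u|\le c_*\mathbf E|\eta_u-\eta'_u|+J\sum_{v\sim u}\mathbf E|\eta_v-\eta'_v|,$$
where $c_*=\sup(b-a)'$. Consequently $\eta^\Gamma_u(t)\to\eta_u(t)$ in $L^1$ as $\Gamma\uparrow\mathbb Z^d$. The infinite system is a Feller process on
$$\mathcal X=\Big\{\eta:\sum_ue^{-|u|}\eta_u<\infty\Big\},$$
equipped with the weighted $\ell^1$ distance.

### 2.2. Drift and unbiased noise

We first fix a small $J>0$ and then let a size parameter $N$ tend to infinity. Constants $c,C$ and those implied by $O(\cdot)$ depend only on $d$. Let
$$\varepsilon=\pm J^7,\qquad |h|\le|\varepsilon|,\qquad \mu=1+2dJ,$$
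and choose the positive rate constants
$$\beta_0=\frac{N(1-\mu\varepsilon^2+h\varepsilon^3)}{\varepsilon^2},\quad \beta_2=\frac3{N\varepsilon^2},\quad \delta_1=\frac{3-\mu\varepsilon^2}{\varepsilon^2},\quad \delta_3=\frac1{N^2\varepsilon^2}. \tag{2}$$
Define
$$y_u=\frac{\eta_u/N-1}{\varepsilon},\qquad n=\frac{N\varepsilon^4}4,\qquad \kappa=\frac32 .$$
The variable $y_u$ moves in steps of size $\Delta=1/(N|\varepsilon|)$, and $n\Delta=|\varepsilon|^3/4$.

Replacing $(\varepsilon,h)$ by $(-\varepsilon,-h)$ leaves (2) unchanged and reverses the sign of $y$. We can therefore treat both phases at once, by proving that the phase $y>0$ is stable for either sign of $\varepsilon$.

Put $x=1+\varepsilon y$. Up to lower-order terms in $N$, the birth and death rates are $N\varepsilon^{-2}\bar b$ and $N\varepsilon^{-2}\bar a$, where
$$\bar b=1-\mu\varepsilon^2+h\varepsilon^3+3x^2,\qquad \bar a=(3-\mu\varepsilon^2)x+x^3 .$$
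For bounded $y$,
$$\bar b-\bar a=\varepsilon^3(\mu y-y^3+h),\qquad \bar b+\bar a=8(1+\kappa\varepsilon y)+O(\varepsilon^2). \tag{3}$$
Thus, to leading order in $N$, the variable $y_u$ has drift $y_u-y_u^3+h+J\sum_{v\sim u}y_v$ and infinitesimal variance $\frac2n(1+\kappa\varepsilon y_u+O(\varepsilon^2))$. Births and deaths nearly balance, and the resulting unbiased noise is slightly stronger in one well than in the other.

**Example (an isolated site).** Remove the migration and set $\mu=1$. The birth–death quasipotential used in [18] is then
$$N\int\ln\frac{\bar a}{\bar b}\,dx=n\int\frac{y^3-y-h}{1+\kappa\varepsilon y}\,dy+O(n\varepsilon^2).$$
The barrier seen from the well near $1$ exceeds the barrier seen from the well near $-1$ by $n(2h-\frac25\varepsilon+O(\varepsilon^2))$. The term $2h$ comes from the drift and the term $-\frac25\varepsilon$ from the noise. Section 3 computes both terms for a site on an interface.

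### 2.3. Large values are rare

Let $f_u$ be the exact drift of $y_u$ at an unfrozen site, and let $r_u$ be the total rate of the jumps that change it. For large $N$, in all states,
$$\begin{aligned}|f_u+y_u^3|&\le\tfrac14|y_u|^3+C\Big(1+\sum_{v\sim u}|y_v|\Big),\\ n\Delta^2r_u&\le C\Big(1+|\varepsilon||y_u|^3+\sum_{v\sim u}|y_v|\Big).\end{aligned} \tag{4}$$

**Proposition 2.1.** *There is $M\ge4$, depending only on $d$, such that the following holds for small $J$ and large $N$. Start $\eta^\Gamma$ from a constant state with $|y|\le4$. Call $(v,j)\in\mathbb Z^d\times\mathbb Z_+$ exceptional if $|y_v(t)|\ge M$ for some $t\in[j,j+1]$. Then for every $\Gamma$ and every finite set $F$,*
$$\mathbf P[\text{all points of }F\text{ are exceptional}]\le e^{-n|F|}.$$

*Proof.* Let $\tau_{v,j}$ be the first time in $[j,j+1]$ at which $|y_v|\ge M$, or $j+1$ if there is none. With $\psi(y)=\sqrt{1+y^2}$, put
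$$Z_t=\sum_{(v,j)\in F}\sum_ue^{-|u-v|+(t\wedge\tau_{v,j})-j}\,\psi\big(y_u(t\wedge\tau_{v,j})\big),$$
$$w_u(t)=\sum_{(v,j)\in F}e^{-|u-v|+t-j}\,\mathbf 1\{t\le\tau_{v,j}\}.$$
Then $w_u\le C$, and $w_v\le e\,w_u$ for $v\sim u$. Also $Z_0+\int_0^\infty\sum_uw_u\,dt\le C|F|$.

The jumps of $nZ$ are $O(|\varepsilon|^3)$. We use $e^r-1\le r+r^2$ for $|r|\le1$, the bounds $|\psi'|,|\psi''|\le1$, and (4). They show that the drift of $e^{nZ}$ is at most $ne^{nZ}$ times
$$\begin{aligned}\sum_uw_u\big[\psi(y_u)+\psi'(y_u)f_u+Cn\Delta^2r_u\big]&\le\sum_uw_u\Big[C+C\sum_{v\sim u}|y_v|-\tfrac14|y_u|^3\Big]\\&\le C\sum_uw_u .\end{aligned}$$
At frozen sites we have used $f_u=r_u=0$ and $|y_u|\le4$.

Hence $\exp(nZ_t-Cn\int_0^t\sum_uw_u\,ds)$ is a supermartingale, and $\mathbf Ee^{nZ_\infty}\le e^{C'n|F|}$. If all points of $F$ are exceptional, then $Z_\infty\ge M|F|$. Take $M\ge C'+1$. ∎

## 3. Bistable behavior at an interface

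### 3.1. The local chain

Let $\Lambda=\{u:|u|\le11\}$ and $z=2e_1+e_2$. Define the integer-valued linear functions
$$\ell(u)=100(u_1-2u_2)+u_2+\sum_{i=3}^d100^iu_i,\qquad \ell'(u)=\ell(u)-2u_2 .$$
Neither vanishes on $\Lambda\setminus\{0\}$. The sign patterns $s=\operatorname{sgn}\ell$ and $s'=\operatorname{sgn}\ell'$ on $\Lambda$ describe two flat interfaces through the origin. Off the line $\mathbb Zz$ they agree, and they are invariant there under translation by $z$. On the line, $s_{kz}=-s'_{kz}=\operatorname{sgn}k$. Note that $s_{e_1}=1$ and $s_{e_2}=-1$.

Fix $\sigma\in\{s,-s,s',-s'\}$. The *local chain* $Y$ is our system on $\Lambda$, written in the variable $y$, with two changes.

1. Sites outside $\Lambda$ are held at $y=-M$. That is, they send molecules along each edge at rate $JN(1-\varepsilon M)$.
2. When $\sigma_uy_u<0$, the rate of the reaction step that moves $y_u$ in the direction $\sigma_u$ is increased by $2|y_u|/\Delta$.

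The second change keeps each site $u\neq0$ in its assigned well most of the time. As $N\to\infty$ the drift of $Y$ tends to $-\nabla E$, where
$$E(y)=\sum_{u\in\Lambda}\big[U_u(y_u)-hy_u\big]-J\sum_{\{u,v\}}y_uy_v,$$
$$U_u(r)=U(r)+\min(\sigma_ur,0)^2,\qquad U(r)=\tfrac14(1-r^2)^2 .$$
The second sum in $E$ is over the edges that meet $\Lambda$. We use three boxes,
$$\mathcal C=[-M-2,3]^\Lambda,\qquad \mathcal C_0=[-M-1,2]^\Lambda,$$
$$\Omega=\{y:\ |y_0|\le2,\ \ 0.9\le\sigma_uy_u\le2\text{ for }u\ne0\},$$
and follow $Y$ only up to its exit time $\zeta$ from the interior of $\mathcal C$.

On $\mathcal C$ we have $\partial_uE=U_u'(y_u)+O(J)$. At a critical point, therefore, $y_0$ is within $O(J)$ of $-1$, $0$ or $1$, and every other $y_u$ is within $O(J)$ of $\sigma_u$ or $0$. If $k$ coordinates are near $0$, then $E=k/4+O(J)$. By the implicit function theorem, $\Omega$ contains exactly three critical points $m^-,m^0,m^+$, with central coordinates near $-1,0,1$. (Continuation from the uncoupled limit is a standard device; see MacKay and Sepulchre [17].)

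If $h$ and the boundary value were zero, the symmetry $y_u\mapsto-y_{-u}$ would give $m^0_0=0$. The differences $d_u$ between that saddle and the actual one satisfy $|d_u|\le C|h|+CJ\sum_{v\sim u}|d_v|$ on $\Lambda$. Iterating this inequality gives
$$m^0_0=O(J^7). \tag{5}$$

The box $\Omega$ is invariant under the gradient flow $\dot y=-\nabla E$. On $\Omega$ the Hessian of $E$ is $\operatorname{diag}(3y_u^2-1)+O(J)$, and $3y_u^2-1\ge1.43$ for $u\ne0$. Hence
$$E(y)-E(m^0)\ge\tfrac12\|y-m^0\|^2-2(y_0-m^0_0)^2,\qquad y\in\Omega. \tag{6}$$
The saddle $m^0$ has one unstable direction, close to the $y_0$-axis. By (6), the two orbits leaving it never cross the hyperplane $y_0=m^0_0$. They therefore converge to $m^+$ and $m^-$, and we call them $\gamma^+$ and $\gamma^-$.

The Hamiltonian of $Y$ is
$$H(y,p)=\lim_{N\to\infty}n^{-1}\sum_{\text{jumps }\xi}\text{rate}(y,\xi)\,(e^{np\cdot\xi}-1).$$
We expand the exponential and use (3). Migration and the added jumps contribute only $O(\varepsilon^2\|p\|^2)$ beyond their drift. For $y\in\mathcal C$ and $\|p\|\le1/|\varepsilon|$ this gives
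$$H(y,p)=-p\cdot\nabla E(y)+\sum_u(1+\kappa\varepsilon y_u)p_u^2+O(\varepsilon^2\|p\|^2). \tag{7}$$
Let $\mathcal L(y,v)=\sup_p[p\cdot v-H(y,p)]$, and let $S(\varphi)=\int\mathcal L(\varphi,\dot\varphi)\,dt$ be the action of a path. If $w=v+\nabla E(y)$ is $O(1)$, concavity shows that the supremum is attained in the range of (7). Then
$$\mathcal L(y,v)=\sum_u\frac{w_u^2}{4(1+\kappa\varepsilon y_u)}+O(\varepsilon^2\|w\|^2). \tag{8}$$

We use the large deviation principle for jump processes with finitely many jump directions and bounded Lipschitz logarithmic rates (Freidlin and Wentzell [11], Chapter 5; Shwartz and Weiss [21], Chapter 5). On a fixed time interval it gives the following, uniformly in the starting point.

- The chain stays in a tube of fixed width around a path $\varphi$ with probability at least $e^{-n(S(\varphi)+o(1))}$, uniformly over paths of bounded action.
- A closed set of paths, all of action at least $S_0$, has probability at most $e^{-n(S_0-o(1))}$.
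- Paths of bounded action are equicontinuous.

Our limiting rates are positive and Lipschitz on $\mathcal C$, and we extend them outside $\mathcal C$ so that the theorem applies. The exact rates differ from them by factors $1+O(1/N)$. This does not affect the estimates, because the likelihood ratio is bounded on paths with at most a fixed multiple of $N$ jumps. For a large multiple, the remaining paths have probability at most $e^{-3n}$.

### 3.2. Effect of the noise on the barriers

With constant noise the quasipotential would be $E$. Its first-order correction solves a transport equation (see, e.g., Bouchet et al. [3]). We need a solution that is regular across the boundary between the two basins. We obtain it from the fact that the flow contracts areas, a property also used by Li and Muldowney [15].

**Proposition 3.1.** *There is a $C^1$ function $\chi$ on $\Omega$ such that*
$$\nabla\chi\cdot\nabla E=\sum_uy_u(\partial_uE)^2,\qquad \|\nabla\chi\|\le C\|\nabla E\|. \tag{9}$$

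*Proof.* Let $f=-\nabla E$, with flow $\Phi_t$. On $\Omega$ the two largest eigenvalues of the symmetric matrix $Df$ have sum at most $1-1.43+O(J)\le-0.4$. Hence
$$\|D\Phi_t\,\xi\wedge D\Phi_t\,\xi'\|\le e^{-0.4t}\|\xi\|\|\xi'\|. \tag{10}$$
Consider the one-forms
$$\omega=\sum_uy_u\,\partial_uE\,dy_u,\qquad \omega_T=\omega+\int_0^T\Phi_t^*(i_f\,d\omega)\,dt .$$
At a point $y$, the integrand maps a vector $\xi$ to $d\omega(D\Phi_tf(y),D\Phi_t\xi)$. This vanishes for $\xi=f(y)$, and by (10) it is bounded by $Ce^{-0.4t}\|f(y)\|\|\xi\|$. So $\omega_T$ converges uniformly to a continuous form $\omega_\infty$ with $\omega_\infty(f)=\omega(f)$ and $\|\omega_\infty\|\le C\|f\|$.

Cartan's formula gives $d\omega_T=\Phi_T^*d\omega$, which tends to zero uniformly by (10). By Stokes' theorem, $\omega_\infty$ has zero integral around every triangle in $\Omega$. As $\Omega$ is convex, $\omega_\infty=d\chi$ for a $C^1$ function $\chi$, and (9) follows. ∎

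Define the corrected energy and the two barriers by
$$W=E-\kappa\varepsilon\chi,\qquad V_\pm=W(m^0)-W(m^\pm)=\tfrac14+O(J).$$
By (9), both $\sum_u(1+\kappa\varepsilon y_u)(\partial_uW)^2$ and $\sum_u(\partial_uE)^2/(1+\kappa\varepsilon y_u)$ equal $\nabla W\cdot\nabla E+O(\varepsilon^2\|\nabla E\|^2)$. Moreover $\nabla W\cdot\nabla E\ge\frac12\|\nabla E\|^2$. So (7) and (8) give, on $\Omega$ and for a large constant $C_1$,
$$H\big(y,(1-C_1\varepsilon^2)\nabla W\big)\le0,\qquad \mathcal L(y,\nabla E)\le(1+C_1\varepsilon^2)\,\nabla W\cdot\nabla E. \tag{11}$$

Let $\theta=J^6$, which exceeds $|m^0_0|$ by (5). From (9) we have $|\chi(y)-\chi(m^0)|\le C\|y-m^0\|^2$. Together with (6), this gives
$$W(y)\ge W(m^0)-8\theta^2\qquad\text{for }y\in\Omega\text{ with }y_0=\theta. \tag{12}$$

### 3.3. Switching times

Let $\delta=J^{23/2}$, and let $B_\pm$ be the open balls of radius $r=J^{12}$ around $m^\pm$. When $V_+$ exceeds $V_-$, there is a time-scale on which the central site switches up and does not switch down.

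**Proposition 3.2.** *Suppose that $V_+-V_-\ge5\delta$, and let $T=\lceil e^{n(V_++V_-)/2}\rceil$. Then, as $N\to\infty$:*

*(i) uniformly over starting points in $B_+$,*
$$\mathbf P\big[\zeta>2T,\ Y_0(t)>\theta\text{ for all }t\in[0,2T]\big]\to1;$$

*(ii) uniformly over starting points in $\mathcal C_0$,*
$$\mathbf P\big[\zeta>2T,\ Y_0(t)>\theta\text{ for all }t\in[T,2T]\big]\to1.$$

*Proof.* The integers $L,L_0,L_1$ below may depend on $J$ but not on $N$. We first collect five facts about paths in $\mathcal C$. The first three come from $\mathcal L(y,v)\ge p\cdot v-H(y,p)$ and (7).

(a) The action is at least $0.99$ times the increase of $E$ over any time interval. Take $p=0.99\nabla E$ on that interval.

(b) For each $u$ in some set of sites, let $I_u$ be a time interval on which $|U_u'(\varphi_u)|\ge10^{-3}$. Then the action is at least $0.99$ times the sum of the increments of $U_u(\varphi_u)$ over $I_u$. Take $p_u=0.99\,U_u'(\varphi_u)\mathbf 1_{I_u}$.

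(c) Let $A\subset\mathcal C$ be compact and contain no critical point. For large $L$, a path that lies in $A$ at $L$ consecutive integer times has action at least $2$.

Indeed, $p=\frac12\nabla E$ gives $\mathcal L-\frac12\frac d{dt}E\ge\frac15\|\nabla E\|^2$. Over a unit interval that starts in $A$, the integral of the left side has a positive lower bound. This follows from equicontinuity if the action is at most $1+\operatorname{osc}_{\mathcal C}E$, and is immediate otherwise. Now sum over the intervals.

(d) From every point of $\mathcal C$ there is a path of duration $L_0$ and action at most $0.005$ that ends within $r/2$ of $m^+$ or $m^-$.

To construct it, let $\bar\sigma_u=\sigma_u$ for $u\ne0$, and let $\bar\sigma_0\in\{\pm1\}$ satisfy $\bar\sigma_0y_0\ge0$ at the starting point. For a small constant $c_1$, follow $\dot\varphi_u=-U_u'(\varphi_u)+c_1\bar\sigma_u$. Within time $C\ln(1/c_1)$ all coordinates are within $0.05$ of $\bar\sigma$. By (8) the action is at most $C(c_1+J)^2\ln(1/c_1)\le0.005$. Then follow the gradient flow, at no cost.

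It follows that, from any state, the time until $\zeta$ or until a visit to $B_-\cup B_+$ at an integer time has mean at most $L_0e^{0.01n}$.

(e) From every point of $B_-$ there is a path of duration $L_1$ and action at most $V_-+\delta$ that ends within $r/2$ of $m^+$. Run $\gamma^-$ backward and then $\gamma^+$ forward, with straight connecting pieces of length $O(r)$ near $m^-$ and $m^0$. By (8) and (11), the action is at most $V_-+O(\varepsilon^2+r^2)$.

*Proof of (i).* Let $\rho$ be the first time at which $E(Y)\ge0.4$ or $Y_0\le\theta$, and let
$$\mathcal K=\{y\in\mathcal C:E(y)\le0.4,\ y_0\ge\theta\}.$$
On $\mathcal K$ all coordinates lie in $(-2,2)$, so $\rho\le\zeta$. Let $\Sigma$ be the open $r$-neighborhood of the critical points in $\mathcal K$ other than $m^+$. Since $m^0,m^-\notin\mathcal K$, we have $E=\frac14+O(J)$ and $y_0=1+O(J)$ on $\Sigma$.

We claim that a path from $B_+$ that reaches $E=0.4$ or $y_0=\theta$ has action at least $V_+-\delta$. Stop it at the first such time. There are three cases.

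- It reaches $E=0.4$. Then (a) gives action at least $0.39$.
- It reaches $y_0=\theta$ after leaving $\Omega$. Then $y_0$ crosses from $0.99$ to $0.01$, and some $\sigma_uy_u$ crosses from $0.99$ to $0.9$. By (b), the action is at least $0.99(0.2498+0.0089)>0.255$.
- It reaches $y_0=\theta$ within $\Omega$. Then (11) and (12) give action at least $V_+-O(J^{12})$.

Now observe $Y$ at its successive visits to $B_+\cup\Sigma$ at integer times. By (c), the next visit or $\rho$ occurs within time $L$, except with probability $e^{-n}$. By the claim, (a) and (b), for large $N$:

- from $B_+$, the time $\rho$ precedes the next visit with probability at most $e^{-n(V_+-2\delta)}$;
- from $B_+$, the next visit precedes $\rho$ and is to $\Sigma$ with probability at most $e^{-0.2n}$;
- from $\Sigma$, the time $\rho$ precedes the next visit with probability at most $e^{-0.1n}$.

By (d), starting in $\Sigma$, the mean number of visits to $\Sigma$ before $\rho$ or a visit to $B_+$ is at most $2L_0e^{0.01n}$. So from $B_+$, the time $\rho$ precedes the next visit to $B_+$ with probability at most
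$$e^{-n(V_+-2\delta)}+2L_0e^{-0.29n}\le2e^{-n(V_+-2\delta)}.$$
Each return takes at least one unit of time. Hence $\mathbf P[\rho\le2T]\le2(2T+1)e^{-n(V_+-2\delta)}\to0$.

*Proof of (ii).* By (b), a path from $\mathcal C_0$ to the boundary of $\mathcal C$ has action at least $2$. All critical points are interior to $\mathcal C_0$. So by (c), the chain started in $\mathcal C_0$ returns there at a positive integer time before $\zeta$, except with probability $e^{-n}$. Thus $\mathbf P[\zeta\le T]\le(T+1)e^{-n}\to0$.

Start next from $B_-$, and let $\tau$ be the first integer time $t\ge L_1$ at which $Y(t)\in B_-\cup B_+$. The only critical points with $E\le0.2$ are $m^\pm$. By (a) and (c), we have $\tau\wedge\zeta\le L_1+L$ except with probability $e^{-0.1n}$. By (d), $\mathbf E[\tau\wedge\zeta]\le L_1+L+1$. By (e), with probability at least $e^{-n(V_-+2\delta)}$ we have $\tau<\zeta$ and $Y(\tau)\in B_+$.

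We repeat such attempts. From any state, the mean time until $\zeta$ or a visit to $B_+$ is then at most
$$L_0e^{0.01n}+(L_1+L+1)e^{n(V_-+2\delta)}=o(T).$$
So $B_+$ is reached before $T\wedge\zeta$ with probability tending to one, and (i) applies from that time on. ∎

### 3.4. Effect of the orientation

We split the difference of the barriers into a drift term and a noise term:
$$V_+-V_-=D-\kappa\varepsilon Q,\qquad D=E(m^-)-E(m^+),\quad Q=\chi(m^-)-\chi(m^+). \tag{13}$$
The reflection $u\mapsto-u$ shows that $\sigma$ and $-\sigma$ give the same values. It remains to compare $s$ with $s'$.

**Lemma 3.1.** *There is $\mathcal M(J)=2+O(J)$ such that $D=h\mathcal M(J)+O(J^{12})$ for both $s$ and $s'$.*

*Proof.* Give each edge its own coupling $J_e$, and drop the terms $\min(\sigma_uy_u,0)^2$, which vanish on $\Omega$. For $\tau\in\{\pm1\}^\Lambda$, let $\mathcal E(\tau)$ be the energy of the critical point near $\tau$. It is analytic in $h$ and the $J_e$ near zero, and it is additive over the connected components of the edges with $J_e\neq0$.

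The coefficient of a monomial in the $J_e$ therefore vanishes unless its edges form a connected set. If these edges lie within $\Lambda$, the coefficient depends only on $h$, the shape of the monomial and the signs at its vertices.

Now $D$ is the difference of two values of $\mathcal E$ that differ only in $\tau_0$. Apart from the constant term $2h+O(h^2)$, only monomials touching the origin contribute. Those of degree at most $11$ do not reach outside $\Lambda$. Up to $O(J^{12})$ we may thus replace the boundary value by zero. After this replacement $D=0$ at $h=0$, because $y_u\mapsto-y_{-u}$ exchanges $m^+$ and $m^-$.

Since $|z|=3$, a connected monomial of degree at most $5$ touches at most two sites of $\mathbb Zz$, and these are consecutive. Its coefficient is affine in each of their signs. Translation by $z$ matches the monomials touching $\{-z,0\}$ with those touching $\{0,z\}$, and it preserves the signs off the line. Hence the part of $D$ of degree at most $5$ in $J$ has the form
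$$A_1(J,h)+A_2(J,h)(\sigma_z+\sigma_{-z}),$$
with the same $A_1,A_2$ for $s$ and $s'$. In both cases $\sigma_z+\sigma_{-z}=0$. With $\mathcal M(J)=\partial_hA_1(J,0)$, we obtain $D=h\mathcal M+O(h^2+|h|J^6+J^{12})$. ∎

Let $g(t)=(1+e^{-2t})^{-1/2}$, which solves $\dot g=g-g^3$, and define
$$G(\lambda)=\int_{-\infty}^\infty\int_0^\infty g(t)\,\dot g(t)\,g(t-t')\,e^{-\lambda t'}\,dt'\,dt,\qquad\lambda>0 .$$
Since $g$ and $\dot g$ are positive, $G'(\lambda)<0$.

**Lemma 3.2.** *There is $q(J)=\frac4{15}+O(J^2)$, independent of $h$ and of the sign of $\varepsilon$, such that*
$$Q=q(J)\pm6G'(2)J^4+O(J^5),$$
*with the upper sign for $s$ and the lower sign for $s'$.*

*Proof.* By (9),
$$\chi(m^0)-\chi(m^\pm)=\int\sum_u\gamma^\pm_u(\dot\gamma_u^\pm)^2\,dt .$$
Write $\gamma^\pm=\bar y+\xi^\pm$ with $\bar y=m^0$. For the moment we treat $J$ and $\bar y$ as independent parameters near $0$ and $\sigma$. For $R\in\{1,2,11\}$ consider the system
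$$\dot\xi_u+U'(\bar y_u+\xi_u)-U'(\bar y_u)=J\sum_{v\sim u}\xi_v\quad\text{for }|u|\le R, \tag{14}$$
with $\xi_u=0$ for $|u|>R$.

*Step 1: analytic dependence.* The space $\mathcal H=\mathbb Rg\oplus H^1(\mathbb R)$ is a Banach algebra. The left side of (14) is a polynomial map of $\xi_u$ from $\mathcal H$ to $\mathbb Rg\oplus L^2(\mathbb R)$.

For $u\neq0$, its derivative at $\bar y_u=\pm1$, $\xi_u=0$ is $\frac d{dt}+2$, which is invertible. For $u=0$, its derivative at $\bar y_0=0$, $\xi_0=\pm g$ is $\frac d{dt}+3g^2-1$. The coefficient $3g^2-1$ tends exponentially to $-1$ at $-\infty$ and to $2$ at $+\infty$. This operator is therefore onto, with kernel spanned by $\dot g$. We remove the kernel by requiring $\xi_0(0)=\pm g(0)$.

By the implicit function theorem, each $\xi_u$ is an analytic function of $\bar y_u$ and of the right side of (14). A second application gives solutions $\xi^{\pm}$ of the whole system, analytic in $(J,\bar y)$. Hence
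$$Q_R(J,\bar y)=\sum_u\int\Big[(\bar y_u+\xi^+_u)(\dot\xi^+_u)^2-(\bar y_u+\xi^-_u)(\dot\xi^-_u)^2\Big]dt$$
is analytic. For $R=11$ and $\bar y=m^0$, the solutions describe the two orbits leaving the saddle, so $Q=Q_{11}(J,m^0)$. By (5) we may set $\bar y_0=0$, at the cost of an error $O(J^7)$.

*Step 2: truncation.* In the norm of $\mathcal H$ we have $\|\xi_u\|\le CJ\sum_{v\sim u}\|\xi_v\|$ for $u\ne0$. Therefore $\|\xi_u\|=O(J^{|u|})$.

Let $\hat\xi$ be the difference between the solutions for a radius $R$ and for a larger radius. It satisfies the same inequality for $|u|\le R$, now including $u=0$, and it is $O(J^{R+1})$ at $|u|=R+1$. Hence $\|\hat\xi_u\|=O(J^{2R+2-|u|})$ for $|u|\le R$. The term of each site in $Q_R$ thus changes by $O(J^{2R+2})$. Uniformly in $\bar y$,
$$Q_{11}-Q_2=O(J^6),\qquad Q_2-Q_1=O(J^4).$$

*Step 3: the nearest neighbors.* Let $R=1$. For $|v|=1$ put $\lambda_v=3\bar y_v^2-1$ and $k_v(t)=e^{-\lambda_vt}\mathbf 1_{t>0}$. Then
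$$\xi_0^\pm=\pm g+O(J^2),\qquad \xi_v^\pm=\pm J\,k_v*g+O(J^2).$$
The contributions of a site $v$ to the two orbits cancel in $Q_1$ up to $O(J^3)$. At the origin, (14) gives
$$\begin{aligned}\int\xi_0\dot\xi_0^2\,dt&=\Big[\frac{\xi_0^3}3-\frac{\xi_0^5}5\Big]_{-\infty}^{\infty}+J\sum_{|v|=1}\int\xi_0\xi_v\dot\xi_0\,dt\\&=\pm\Big(\frac2{15}+J^2\sum_{|v|=1}G(\lambda_v)\Big)+O(J^3).\end{aligned}$$
By analyticity and Step 2,
$$Q=\frac4{15}+2J^2\sum_{|v|=1}G(\lambda_v)+J^3P_1+J^4P_2+O(J^6), \tag{15}$$
where $P_i$ is an analytic function of $J$ and $(\bar y_u)_{1\le|u|\le i}$. These functions are the same for $s$ and $s'$, because the two patterns agree on $|u|\le2$.

*Step 4: the two patterns.* Let $d_u$ be the saddle for $s$ minus the saddle for $s'$. Then $d_u=s_u-s'_u+O(J)$ and $d_0=O(J^7)$. Subtracting the equations for the two saddles gives
$$d_u=\tfrac J2\,(1+O(J))\sum_{v\sim u}d_v,\qquad 1\le|u|\le2 .$$
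On $|u|\le3$ the patterns differ only at $\pm z$, where $s-s'=\pm2$. So on $|u|=2$, up to $O(J^2)$, the only nonzero values are $d_{\pm2e_1}=d_{\pm(e_1+e_2)}=\pm J$. On $|v|=1$, up to $O(J^3)$, the only nonzero values are
$$d_{\pm e_1}=\pm J^2,\qquad d_{\pm e_2}=\pm\tfrac12J^2 .$$
Consequently $J^3P_1$ and $J^4P_2$ differ by $O(J^5)$ between the two patterns. The two values of $\sum_v\lambda_v$ differ by
$$6\sum_{|v|=1}s_vd_v+O(J^3)=12\big(1-\tfrac12\big)J^2+O(J^3)=6J^2+O(J^3).$$
Since $\lambda_v=2+O(J)$, equation (15) gives $Q(s)-Q(s')=12G'(2)J^4+O(J^5)$.

Finally, let $q(J)$ be the average of $Q(s)$ and $Q(s')$ at $h=0$. Restoring $h$ changes each of them by $O(J^7)$. ∎

**Proposition 3.3.** *Let $h=\varepsilon h_*(J)$, where $h_*(J)=\kappa q(J)/\mathcal M(J)=\frac15+O(J)$. Take $\sigma=\pm s$ if $\varepsilon>0$, and $\sigma=\pm s'$ if $\varepsilon<0$. Then*
$$V_+-V_-=9|G'(2)|\,J^{11}+O(J^{12}).$$
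*In particular, Proposition 3.2 applies when $J$ is small.*

*Proof.* Insert Lemmas 3.1 and 3.2 into (13). The terms $h\mathcal M$ and $\kappa\varepsilon q$ cancel. What remains is $-9\varepsilon G'(2)J^4$ for $s$ and $9\varepsilon G'(2)J^4$ for $s'$, up to $O(J^{12})$. ∎

## 4. Bistable behavior on the whole lattice

### 4.1. A contour lemma

Proposition 3.2 will show that a site is reliably positive if the sites on one side of it are positive. A failure at a site therefore needs either a rare error or earlier failures on both sides. The next lemma counts the errors behind a failure. It is a two-direction version of the argument of Toom [22], in the spirit of Berman and Simon [2] and Gács [12]. As in Hartarsky and Szabó [13], no bound on the speed at which failures spread is required.

**Lemma 4.1.** *Consider a finite totally ordered set with an integer-valued function $\ell$, in which some elements are marked as errors. Suppose that every other element $x$ has two earlier parents $x^+,x^-$ with*
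$$1\le\ell(x^+)-\ell(x)\le K,\qquad 1\le\ell(x)-\ell(x^-)\le K .$$
*Join each such element to its parents. Then every element lies in a connected set $X$ containing at least $|X|/(2K+2)$ errors.*

*Proof.* Let $e(X)$ be the number of errors in $X$, and let $\bar e(X)$ be the number of other elements. We claim that for $x,x'$ in the same component there is a connected set $X(x,x')$ containing both, with
$$\ell(x)-\ell(x')+\bar e(X)\le(2K+1)(e(X)-1). \tag{16}$$
The case $x=x'$ gives the lemma.

Add the elements in order. A new error is isolated, and the singleton satisfies (16). Suppose instead that the new element $w$ has parents.

If old elements $x,x'$ become connected through $w$, then $x$ was in the component of one parent $p$, and $x'$ was in the different component of the other parent $p'$. Take the disjoint union $X(x,p)\cup\{w\}\cup X(p',x')$. Adding the two inequalities and using $\ell(p)-\ell(p')+1\le2K+1$ gives (16).

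For a pair involving $w$, replace $w$ by $w^+$ in the first position and by $w^-$ in the second. Take the set already found for the resulting pair of old elements, and add $w$ to it. This increases $\bar e$ by at most one, while restoring $w$ decreases $\ell(x)-\ell(x')$ by at least one. ∎

### 4.2. Two stationary distributions

**Theorem 4.1.** *Let $d\ge2$. There is $J_0>0$ with the following property. For $0<J<J_0$, choose the rate constants (2) with $\varepsilon=J^7$ and $h=\varepsilon h_*(J)$. For every $\alpha\in(0,\frac12)$ and all sufficiently large $N$, Schlögl's second model on $\mathbb Z^d$ has translation-invariant stationary distributions $\nu_+$ and $\nu_-$ with*
$$\nu_+(\eta_0>N)\ge1-\alpha,\qquad \nu_-(\eta_0<N)\ge1-\alpha .$$
*For each such $J$ and $N$, the conclusion also holds for all $(\beta_0,\beta_2,\delta_1,\delta_3)$ in a neighborhood of the values (2).*

*Proof.* Allow either sign of $\varepsilon$, with $h=\varepsilon h_*(J)$. Both signs describe the same process. Let $\sigma=s$ if $\varepsilon>0$ and $\sigma=s'$ if $\varepsilon<0$. Put $A=\{v\in\Lambda:\sigma_v=1\}$, and let $T$ be as in Proposition 3.2. Start $\eta^\Gamma$ from a constant state with $y\in[3,4]$.

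*Step 1: bad cells and errors.* Call a cell $(u,k)\in\mathbb Z^d\times\mathbb Z_+$ *bad* if $y_u(t)\le\theta$ for some $t\in[kT,(k+1)T)$. Bad cells have $u\in\Gamma$. Put $t_k=\max(k-1,0)T$.

For each cell, run the local chains for $\sigma$ and for $-\sigma$ on $u+\Lambda$, from time $t_k$, using the same Poisson measures as $\eta^\Gamma$. For $k\ge1$, start them at a fixed state in $[-M-1,-M]^\Lambda$. For $k=0$, start each at a fixed state in its ball $B_+$.

- The cell is an *error of the first kind* if some $(v,j)$ with $|v-u|\le12$ and $t_k\le j<(k+1)T$ is exceptional.
- It is an *error of the second kind* if one of its two local chains leaves the interior of $\mathcal C$ by time $(k+1)T$, or has central coordinate at most $\theta$ at some time in $[kT,(k+1)T]$.

Call two cells *separated* if $|u-u'|>24$ or $|k-k'|\ge2$. Errors of the second kind at pairwise separated cells are independent. By Propositions 3.2 and 3.3, their probability tends to zero as $N\to\infty$.

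By Proposition 2.1, any $m$ pairwise separated cells are all errors of the first kind with probability at most $(CTe^{-n})^m$, and $T\le e^{0.26n}$. So there is $p_N\to0$, independent of $\Gamma$, such that
$$\mathbf P[m\text{ given pairwise separated cells are errors of a given kind}]\le p_N^m. \tag{17}$$

*Step 2: comparison.* Suppose that $(u,k)$ is not an error, and let $Y$ be its local chain for $\sigma$. We claim that if $t\le(k+1)T$ and $y_v>\theta$ during $[t_k,t)$ for all $v\in u+A$, then $Y\le y$ on $u+\Lambda$ during $[t_k,t]$.

The inequality holds at time $t_k$. It always holds at frozen sites, where $Y_v<3\le y_v$. It also holds at the sites adjacent to $u+\Lambda$, where $Y_v=-M<y_v$.

At any other site $v$, a Poisson point moves $Y_v$ and $y_v$ by at most one step, and never in opposite directions. The order can therefore be broken only when $Y_v=y_v$. In that case:

- the original birth, death and emigration rates agree;
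- immigration from a neighbor preserves the order, since the neighbors' counts are ordered in the same way;
- an added jump at a site with negative assigned sign only lowers $Y_v$;
- an added jump at $v\in u+A$ requires $Y_v<0$, which is impossible since $Y_v=y_v>\theta$.

This proves the claim. The same argument applies to $-\sigma$ and $u-A$.

Now suppose that $(u,k)$ is bad but not an error, and let $t$ be the first time in $[kT,(k+1)T)$ with $y_u(t)\le\theta$. Both local chains have central coordinate above $\theta$ at time $t$. By the claim, some site of $u+A$ and some site of $u-A$ were at or below $\theta$ at times in $[t_k,t)$. Thus $(u,k)$ has two bad parent cells, with time index $k$ or $k-1$, whose first bad times are strictly earlier than $t$.

*Step 3: counting.* Fix $k$. The bad cells with time index at most $k$ form a finite set, which we order by first bad time, breaking ties arbitrarily. Lemma 4.1 applies, with the function $\ell(u)$ or $\ell'(u)$ and a constant $K=K(d)$.

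Regard two cells as adjacent if $|u-u'|\le11$ and $|k-k'|\le1$. This graph has bounded degree, so there are at most $C^m$ connected sets of $m$ cells containing $(0,k)$. If $(0,k)$ is bad, then for some $m$ one of these sets contains at least $m/(2K+2)$ errors. It then contains at least $cm$ pairwise separated errors of a single kind. By (17),
$$\mathbf P[(0,k)\text{ is bad}]\le2\sum_{m\ge1}(2C)^m\,p_N^{cm}\le\alpha \tag{18}$$
for large $N$, uniformly in $k$ and $\Gamma$.

*Step 4: the infinite system.* Letting $\Gamma\uparrow\mathbb Z^d$ gives $\mathbf P[y_0(t)>\theta]\ge1-\alpha$ for all $t\ge0$.

The laws of $\eta(t)$ are translation invariant, and $\mathbf E\sum_ue^{-|u|/2}\eta_u(t)$ is bounded in $t$. They are therefore tight in $\mathcal X$. By the Feller property, any limit point $\nu$ of their time averages is stationary. It is translation invariant and satisfies $\nu(y_0>\theta)\ge1-\alpha$.

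For $\varepsilon>0$ the event $\{y_0>\theta\}$ implies $\eta_0>N$, and for $\varepsilon<0$ it implies $\eta_0<N$. This gives $\nu_+$ and $\nu_-$.

*Step 5: nearby rate constants.* Keep $J$, $N$, $T$ and the variable $y$ fixed, and perturb the four rate constants. The proof of Proposition 2.1 uses only (4), which survives a sufficiently small perturbation.

An error of the second kind concerns two stopped chains with finitely many states on a finite time interval. Its probability is therefore continuous in the rate constants. We may choose $p_N$ strictly larger than this probability. Then (17) and (18) persist for both signs of $\varepsilon$, and the rest of the proof is unchanged. ∎

## 5. Discussion

In two or more dimensions, Schlögl's second model can remember its initial phase forever, even though molecules are created spontaneously at every site. The two parts of the dynamics play different roles in this:

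- The drift provides two stable states at each site. Its contribution to the preference at an interface does not distinguish the two orientations (Lemma 3.1).
- The unbiased noise changes the relative stability of the two states, as it does in the well-mixed systems of [18]. On the lattice this change depends on how quickly the neighbors of a switching site relax. Their relaxation rates depend in turn on sites farther away, and hence on the orientation of the interface (Lemma 3.2).

The rates have all the symmetries of the lattice, so no preferred direction is built into the model. Coexistence nevertheless holds on an open set of parameters, whereas for the Ising model it requires the external field to vanish exactly.

The region we obtain is very small, and we have no explicit value for the required $N$. We do not determine the full coexistence region or the number of extremal stationary distributions. The argument needs two inequivalent orientations of an interface, so it says nothing about $d=1$.
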